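# Convergence to self-similarity for the thin-film equation with mobility exponent $1\le n<3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for $1\le n<3$, every compactly supported strong solution of $h_t+(h^nh_{xxx})_x=0$ on the line converges to the source-type solution of the same mass. This includes Navier slip, $n=2$. We obtain the sharp $L^1$ rate $t^{-1/(n+4)}$, the first correction term, and the asymptotic position of the outer contact lines. No smallness, symmetry or connectedness of the support is assumed. For $1\le n\le 2$ we also allow a scale-invariant gravity term of any strength. The proof rests on a new Lyapunov functional in mass coordinates.

## 1. Introduction

Consider

$$h_t+j_x=0,\qquad j=h^n(h_{xxx}-g\,h^2h_x),\qquad x\in\mathbb R,\tag{1.1}$$

with $g\ge0$ and zero contact angle. The source-type solutions are

$$h_*(t,x)=\lambda^{-1}U(x/\lambda),\qquad \lambda=\lambda(t)=((n+4)t)^{1/(n+4)}.$$

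Here $U$ is a *profile*. By this we mean an even function in $C^1(\mathbb R)$, positive and smooth on an interval $(-\ell,\ell)$ and zero outside it, such that

$$U^{n-1}(U'''-gU^2U')=y\quad\text{on }(-\ell,\ell),\tag{1.2}$$

and, as $d:=\ell-|y|\to0$,

$$U\sim Cd^2\ \ (n<\tfrac32),\qquad U\sim Cd^2|\log d|^{2/3}\ \ (n=\tfrac32),\qquad U\sim Cd^{3/n}\ \ (n>\tfrac32).\tag{1.3}$$

For $g=0$ and $0<n<3$ there is exactly one profile of each mass, and there are no source-type solutions for $n\ge3$ (Bernis, Peletier and Williams [7]). For $g>0$, existence and (1.3) are due to Beretta [2]; see also [20].

### Previous results

Compactly supported solutions have long been expected to approach $h_*$. See the discussion in [1] and the numerical evidence in [8].

* **$n=1$, $g=0$.** Carrillo and Toscani [12] proved convergence with the sharp $L^1$ rate. Refinements and higher-dimensional versions appear in [10, 11, 15, 21, 23]. They use the explicit profile and a link with the porous medium equation that is special to this case.
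* **$n=1$, $g>0$.** Gnann and Ibrahim [16] proved convergence for small perturbations of $U$ in a weighted $H^6$ norm. Parsch [22] treated general data when the second-order term is sufficiently small and satisfies a growth restriction.
* **$n\ne1$.** The support grows at most like $t^{1/(n+4)}$ [4, 18]. Travelling waves are stable under small perturbations for $n\in(1,3)\setminus\{3/2\}$ [14, 17]. To my knowledge, convergence to $h_*$ was not known for any $n\neq1$.

### The result

Integrals containing negative powers of a nonnegative function, or its derivatives of order at least two, are taken over its positivity set.

A *strong solution* is a continuous function $h\ge0$ on $(0,\infty)\times\mathbb R$ with the following properties on every compact time interval in $(0,\infty)$.

* **(S1)** The support is bounded, $h\in L^\infty_tH^1_x$, $h$ is smooth on $\{h>0\}$, and $h(t)\in C^1(\mathbb R)$ for a.e. $t$.
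* **(S2)** $\iint h^nh_{xxx}^2<\infty$, and (1.1) holds in distributions with $j=0$ on $\{h=0\}$.
* **(S3)** $\iint (h^{k-4}h_x^4+h^{k-2}h_{xx}^2)<\infty$ whenever $\max(\frac32,n)<k<3$.

These are the standard energy and entropy bounds. For $g=0$, such solutions exist for all compactly supported nonnegative $H^1$ data [3, 4, 6, 9]. For the theory with a second-order term see [9, 13]. We do not need uniqueness of solutions.

**Theorem.** *Assume either $1\le n<3$ and $g=0$, or $1\le n\le2$ and $g\ge0$. Let $h$ be a strong solution and $U$ a profile with the same mass $M>0$. Then, as $t\to\infty$:*

1. *$\lambda h(t,\lambda\,\cdot)\to U$ in $H^1(\mathbb R)$, and hence uniformly.*
2. *$\lambda^{-1}\min\operatorname{supp}h(t)\to-\ell$ and $\lambda^{-1}\max\operatorname{supp}h(t)\to\ell$.*
3. *The centre of mass of $h(t)$ has a finite limit $x_\infty$, and*
$$\|h(t)-h_*(t,\cdot-x_\infty)\|_{L^1}=O(\lambda^{-\vartheta})\quad\text{for every }\vartheta<\tfrac32 .$$

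Since $\|U'\|_{L^1}=2U(0)$, part 3 gives

$$\lambda\,\|h(t)-h_*(t)\|_{L^1}\to2U(0)|x_\infty| .$$

Thus the rate $t^{-1/(n+4)}$ holds and is sharp.

The case $n=g=1$ gives global $L^1$ and $H^1$ convergence for the equation of [16]. Also, $h_*$ is itself a strong solution, by (1.2), (1.3) and (3.2) below. The theorem therefore implies uniqueness of the profile of a given mass for $g>0$ and $1\le n\le2$, which was left open in [2, 20].

The theorem does not cover $n<1$, or $g>0$ with $n>2$. The exponent $3/2$ is not claimed to be optimal.

### Method

For $n\ne1$ the rescaled equation has no known gradient structure. We compare the solution with $U$ at points of equal cumulative mass, as in [16]. We then add two terms to the energy: a functional that is linear in the particle positions, and a weighted version of the entropies $\int h^\beta$ of [3, 6, 9]. Both terms carry the same weight $P$. For $n=1$, $4P$ is the coefficient $\Phi$ in the Hessian of [16].

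After adding exact derivatives, in the spirit of [19], the dissipation of this functional becomes pointwise nonnegative. The information needed about the non-explicit profile comes from a monotonicity property of $d\log P/d\log U$.

We write $\lesssim$ and $\asymp$ for one-sided and two-sided bounds up to positive constants.

## 2. The profile

On $(-\ell,\ell)$ define

$$P(y)=\int_y^\ell zU(z)^{2-n}dz,\qquad \Pi=\frac P{U^2},\qquad\theta=\frac{U'}U,$$

$$\alpha=\frac{P'}{\theta P},\qquad \alpha_0=\tfrac52-n,\qquad\gamma=\alpha-\alpha_0 .$$

Let $\nu=\min(2,3/n)$. By (1.3),

$$P\sim\frac{\ell\, d\,U^{2-n}}{1+(2-n)\nu}\quad(d\to0),\qquad d^2\lesssim U\lesssim d,\qquad d^3\lesssim U^n.\tag{2.1}$$

For a function $u$ put

$$\sigma[u]=uu_{xx}-\tfrac12u_x^2-\tfrac g4u^4,$$

so that its flux is $j=u^{n-1}\sigma_x$. By (1.2), $\sigma[U]+P$ is constant. The constant is the limit of $UU''$ at $\ell$, and it vanishes because $U'$ is bounded and $1/U$ is not integrable. Hence $\sigma[U]=-P$, that is,

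$$\theta'=-\tfrac12\theta^2-\Pi+\tfrac g4U^2.\tag{2.2}$$

**Lemma 1.** *Let $1\le n<3$ and $g\geq0$.*

* *(a) $\sqrt U$ is concave on $[-\ell,\ell]$. As $d\to0$, we have $d|\theta|\to\nu$ and $\alpha\to\max(\alpha_0,\frac23(3-n))$.*
* *(b) $\gamma\ge0$ and $\gamma\theta^2+|\theta/y|\le\Pi$.*
* *(c) If $g=0$, then $\frac23(3-n)\le\alpha\le\frac34(3-n)$.*
* *(d) If $n\le2$, then $U^{4-n}\le\frac{4-n}2P^2$ and $\gamma^2\theta^2\le\frac23\alpha_0\Pi$.*

*Proof.* By symmetry we work on $[0,\ell)$. The function $-U'$ vanishes at $0$ and $\ell$, and $(-\partial_y^2+gU^2)(-U')=yU^{1-n}$. The maximum principle and Hopf's lemma give $U'<0$ on $(0,\ell)$ and $U''(0)<0$. In particular, $\alpha$ is smooth and positive, including at $0$.

*Step 1: proof of (a).* Put $P_0=P-\frac g4U^4=-2U^{3/2}(\sqrt U)''$. Then $P_0(0)>0$, $P_0(\ell)=0$, and

$$P_0'=yU^{2-n}\big(gU^{n+1}|U'|/y-1\big).$$

On a component of $\{P_0<0\}$ the function $|U'|/\sqrt U$ decreases, so the bracket is nonincreasing. Then $P_0$ cannot decrease from zero and later return to zero. Hence $P_0\ge0$, and $|\theta|$ is increasing by (2.2).

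Since $\sqrt U$ is concave, the monotone density theorem allows us to differentiate (1.3), giving $d|\theta|\to\nu$. By (2.1), $\alpha\to1/\nu+2-n$, which is the stated limit.

*Step 2: $\gamma\ge0$.* We may assume $\alpha_0>0$. Put

$$S=\sqrt U\,P|\theta|\gamma=yU^{\alpha_0}+\alpha_0PU^{-1/2}U'.$$

This function vanishes at $0$, and also at $\ell$ since $|S|\lesssim U^{\alpha_0}$. Differentiation gives

$$S'=P^2U^{-3/2}Q,\qquad Q=\frac{U^{4-n}}{P^2}+\frac{\alpha_0gU^4}{4P}-\alpha_0.\tag{2.3}$$

Where $S<0$ we have $\alpha<\alpha_0\le(4-n)/2$, so $Q$ is strictly decreasing. As in Step 1, the set $\{S<0\}$ must be empty.

*Step 3: $\alpha$ is nonincreasing.* Logarithmic differentiation of $\alpha=-yU^{2-n}/(\theta P)$ gives

$$W:=\frac{\theta\alpha'}\alpha=\Pi-\frac g4U^2+\frac\theta y-\gamma\theta^2.\tag{2.4}$$

Differentiate again, using $\Pi'=(\alpha-2)\theta\Pi$ and $\theta'=-W+\theta/y-(\gamma+\frac12)\theta^2$. The result is

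$$W'+\Big(\frac1y+2(1-\gamma)\theta\Big)W=-\frac{\alpha\theta^2}yR,$$

where

$$R=4-\frac{3(3-n)}\alpha+y|\theta|\gamma\Big(3-\frac{2(3-n)}\alpha\Big)-\frac g4PU^n(4-\alpha).$$

Set $\widetilde W=-yW\exp\int_0^y2(1-\gamma)\theta$. Then $\widetilde W(0)=0$. On $(0,\ell)$, $\widetilde W$ has the sign of $\alpha'$ and $\widetilde W'$ has the sign of $R$.

Suppose $(y_0,y_1)$ is a component of $\{\widetilde W>0\}$. Then $R(y_0)\ge0$. Since $\gamma\geq0$, this forces $\alpha(y_0)\ge\frac23(3-n)$. Together with Step 2, this shows that $\alpha(y_0)$ is at least the limit of $\alpha$ at $\ell$.

As $\alpha$ increases strictly on $(y_0,y_1)$, we must have $y_1<\ell$. Hence $R(y_1)\le0$, which forces $\alpha(y_1)<4$. But now every term of $R$, taken with its sign, is nondecreasing on $[y_0,y_1]$, and $-3(3-n)/\alpha$ increases strictly. This contradicts $R(y_1)\le0\le R(y_0)$.

Thus $W\ge0$, and (2.4) gives (b). The lower bound in (c) follows from monotonicity and (a). The upper bound follows from monotonicity and $R(0)\le0$, which holds because $\widetilde W\le 0$.

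*Step 4: proof of (d).* By (b), $U|U'|\le yP$. Hence $-(U^{4-n})'\le-\frac{4-n}2(P^2)'$, and integration over $(y,\ell)$ gives the first claim.

Next put $v=\gamma|\theta|/\sqrt\Pi=S\sqrt UP^{-3/2}$. By (2.3) and $\alpha_0\ge\frac12$,

$$v'=\sqrt\Pi\,Q+\tfrac12(3\alpha-1)|\theta|v\ge\sqrt\Pi\,\big(\tfrac32v^2-\alpha_0\big).$$

If $v^2>\frac23\alpha_0$ at some point, then $v$ increases from that point on. This is impossible, because $v^2\le\gamma$ by (b), and the limit of $\gamma$ at $\ell$ is at most $\frac16<\frac23\alpha_0$. ∎

## 3. The Lyapunov functional

We distinguish two cases:

$$\textbf{Case I: }\ 1\le n\le2,\ \ g\ge0,\ \ q=\tfrac52;\qquad\qquad\textbf{Case II: }\ 2<n<3,\ \ g=0,\ \ q=3.$$

Put $\beta=q-n$. Thus $\beta\in[\frac12,\frac32]$ in Case I and $\beta\in(0,1)$ in Case II. Define

$$A=y^2U^{2-n},\quad \zeta=PU^{-\beta},\quad w=\beta PU^{n-2},\quad\varphi=-\frac yw=\frac{\alpha\theta}\beta,\quad\Delta=\varphi-\theta .$$

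Then

$$(yP)'=P-A,\qquad \int A=\int P,\qquad \frac{w'}w=(q-2)\theta+\beta\Delta,\qquad\frac{\zeta'}\zeta=\beta\Delta.\tag{3.1}$$

By (2.1), (2.2) and Lemma 1(a),

$$w\asymp d,\quad\zeta\asymp dU^{2-q},\quad|\theta|+|\varphi|\lesssim d^{-1},\quad\Pi+|\theta'|+|\varphi'|\lesssim d^{-2},\quad A\lesssim U^2d^{-3}.\tag{3.2}$$

### Mass coordinates

Call $u\in C_c^1(\mathbb R)$ *admissible* if it is nonnegative, has mass $M$, is smooth on $\{u>0\}$, and the spatial integrals in (S3) are finite for it. Define $y(x)\in[-\ell,\ell]$ by

$$m(x):=\int_{-\infty}^xu=\int_{-\ell}^{y(x)}U.$$

Profile quantities are evaluated at $y(x)$. On the bounded interval $\Omega=\{x:|y(x)|<\ell\}$ put

$$r=u/U=y_x .$$

On $\{u>0\}$ a prime means $\partial_y=r^{-1}\partial_x$, and we set $p=r'/r$.

Integrals $dy$ are over the image of $\{u>0\}$, which has full measure in $(-\ell,\ell)$. Integrals $dx$ involving $r$ or $P$ are over $\Omega$, including any dry parts, where $r=0$.

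From $u_x=ru(p+\theta)$ and (2.2) we obtain

$$\sigma=U^2r^4Y-Pr^4,\qquad Y=p'+\tfrac32p^2+2\theta p.\tag{3.3}$$

### Integration by parts

Let $\mu=\min(m,M-m)$, so that $\mu\asymp dU$. Put

$$\Lambda_0=|u_x/u|+|u_{xx}/u|^{1/2},\qquad\Lambda=\Lambda_0+u/\mu .$$

By (3.2),

$$|p|+|p'|^{1/2}+1/d\lesssim\Lambda/r.\tag{3.4}$$

Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$, and write $\chi_\varepsilon=\chi(\cdot/\varepsilon)$.

**Lemma 2.** *For admissible $u$,*

$$\int\big[wU^2r^{q+3}(\Lambda/r)^4+U^2r^3(\Lambda/r)^2\big]dy=\int_{\{u>0\}}\big[\beta\zeta u^q\Lambda^4+u^2\Lambda^2\big]dx<\infty.\tag{3.5}$$

*Along a strong solution this quantity is locally integrable in time. If $G$ is locally Lipschitz on $\{u>0\}$ and $|G'|+|G|\Lambda/r$ is integrable in $y$, then $\int G'dy=0$.*

*Proof.* We have

$$\int\frac{u^{k+4}}{(m+\varepsilon)^4}dx=\frac{k+3}3\int\frac{u^{k+2}u_x}{(m+\varepsilon)^3}dx.$$

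Apply Hölder's inequality, let $\varepsilon\to0$, and argue in the same way with $M-m$. This gives $\int u^k\Lambda^4\lesssim\int u^k\Lambda_0^4$, which is controlled by (S3). Also $u^2\Lambda^2\le u^k\Lambda^4+u^{4-k}$.

In Case I, $\zeta$ is bounded and we take $k=\frac52$. In Case II,

$$u^3\lesssim\mu\|u_x\|_2^2\lesssim U^{3/2}\|u_x\|_2^2,\qquad\text{so}\qquad\zeta\asymp U^{-\beta/3}\le Cu^{-2\beta/3},\tag{3.6}$$

with $C$ depending on $\|u_x\|_2$. We then take $k=3-\frac23\beta\in(n,3)$.

For the last assertion, integrate $(\chi_\varepsilon(u)G)'$. Since $|(\chi_\varepsilon(u))'|\lesssim(\Lambda/r)\mathbf 1_{\{u<2\varepsilon\}}$, dominated convergence applies. ∎

Every integration by parts in the rest of this section and in Section 4 is an application of this rule. In each case, (3.2) and (3.4) bound $|G'|+|G|\Lambda/r$ by a multiple of the left integrand in (3.5).

### The functional and its dissipation

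Define

$$F=\int\Big(\frac{u_x^2}2+\frac{gu^4}{12}\Big)dx,\qquad L=\int P\,dx,\qquad H=\int P\,\frac{r^{\beta-1}-1}{\beta-1}\,dy,$$

where the quotient means $\log r$ if $\beta=1$. Our functional is

$$\boxed{\ \mathcal E=F+2L+H-\tfrac73\int P\,dy .\ }$$

We have $3F=-\int\sigma\,dx$, and (3.3) gives $\sigma/r=(U^2r^3p)'-\frac32U^2r^3p^2-Pr^3$. Therefore

$$F=\int\big(\tfrac12U^2r^3p^2+\tfrac13Pr^3\big)dy,\qquad\mathcal E=\int\big(\tfrac12U^2r^3p^2+PV(r)\big)dy+2L_0,\tag{3.7}$$

where

$$L_0=\int_{\{u=0\}}P\,dx,\qquad V(r)=\frac{r^3}3+\frac2r+\frac{r^{\beta-1}-1}{\beta-1}-\frac73 .$$

Since $V(1)=0$ and $V_r=(r^4+r^\beta-2)/r^2$, we have

$$V\asymp V_0:=\tfrac13r^3+r^{-1}-\tfrac43\ge0 .$$

Next put

$$\xi=-u^{n-2}(\zeta u^\beta)_x=r^{q-1}(y-wp)$$

and

$$D=\int U^{n-2}r^{n-1}\sigma'^2dy,\quad K=\int yr^{n-1}\sigma'dy,\quad N=\int Ar^{n-1}dy,\quad J=-\int\xi'\sigma\,dy.$$

Lemma 2 controls $J$. It also controls $N$, because $r^{n-1}\le1+r^{q+3}$. When $D=\int j^2u^{-n}dx$ is finite, the integral $K$ converges absolutely by Cauchy–Schwarz, and

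$$\mathcal D:=D-2K+N=\int U^{n-2}r^{n-1}\big((\sigma+P)'\big)^2dy\ge0.$$

We will show in Section 5 that $\mathcal E$ decreases along the rescaled flow at the rate

$$\mathcal G:=\mathcal D+J-N-3F+2L-\int Pr^{\beta-1}dy.\tag{3.8}$$

## 4. The main inequality

**Proposition 3.** *There is $c_0>0$ such that $\mathcal G\ge\mathcal D+c_0\mathcal E$ for every admissible $u$ with $D<\infty$.*

All integrals in this section are in $y$.

### Step 1: expanding $J$

By (3.1), $-\xi'=r^{q-1}(wX-1)$, where

$$X=p'+(q-1)p^2+\big[(2q-3)\theta+(q-1+\beta)\Delta\big]p .$$

Integrating the derivatives of $U^2r^{q+3}p$, $\xi Pr^4$ and $yPr^{q+3}$ gives, respectively,

$$-\int U^2r^{q+3}Y=(q+\tfrac32)\int U^2r^{q+3}p^2,$$

$$\int\xi'Pr^4=\int r^{q+3}\big[A-(4+\beta)yPp+4wPp^2\big],$$

$$(q+3)\int yPr^{q+3}p=\int(A-P)r^{q+3}.$$

Using (3.3) and $q+3=(n-1)+(4+\beta)$, we find

$$J=J_1+\int\frac{(n-1)A+(4+\beta)P}{q+3}\,r^{q+3},$$

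where

$$J_1=\int U^2r^{q+3}\big[w(XY+4\Pi p^2)+(q+\tfrac32)p^2\big].$$

Because $n\ge1$, Young's inequality gives $r^{n-1}\le\frac{n-1}{q+3}r^{q+3}+\frac{4+\beta}{q+3}$. Apply this to $N$, and use $\int A=\int P$ and (3.7). We obtain

$$\mathcal G\ge\mathcal D+2L_0+J_1-\frac32\int U^2r^3p^2+\int Pf(r),\tag{4.1}$$

where

$$f(r)=f_\beta(r)=\frac{4+\beta}{q+3}(r^{q+3}-1)+\frac2r-r^{\beta-1}-r^3 .$$

### Step 2: a lower bound for $f$

We claim that

$$f\ge c_1r^{3-q}(1-r^q)^2+V_0,\qquad c_1=\tfrac9{11}\ \text{ in Case I},\quad c_1=\tfrac23\ \text{ in Case II}.\tag{4.2}$$

For fixed $q$ and $r$, $f_\beta$ is concave in $\beta$.

In Case I, the difference $f_{3/2}-f_{1/2}=\frac2{11}(r^{11/2}-1)-r^{1/2}+r^{-1/2}$ vanishes at $1$, and its derivative has the sign of $r-1$. Hence $f\ge f_{1/2}$. Moreover,

$$f_{1/2}-\tfrac9{11}r^{1/2}(1-r^{5/2})^2=\tfrac2r-r^{-1/2}-\tfrac9{11}(1+r^{1/2})+\tfrac7{11}r^3\ge\tfrac32V_0,$$

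by the inequalities $r^{-1/2}\le\frac12(1+r^{-1})$ and $r^{1/2}\le\frac16(5+r^3)$.

In Case II, $f_1-f_0=\frac16(r^6-1)+r^{-1}-1\ge0$ and $f_0=\frac23(1-r^3)^2+V_0$. This proves (4.2).

### Step 3: $J_1$ is a sum of squares

We find functions $\delta(y)$ and $\Gamma(y)$ such that

$$J_1=\int U^2r^{q+3}(wZ^2+\Gamma p^2),\qquad Z=p'+(q-1)p^2+(2\theta+\delta)p.\tag{4.3}$$

*Case I.* Here $\beta=\alpha_0$ and $\Delta=\gamma\theta/\beta$. Take $\delta=\frac12(\beta+\frac32)\Delta$. Then $X=Z+\delta p$ and $Y=Z-\delta p$, so (4.3) holds with

$$\Gamma=4+w(4\Pi-\delta^2).$$

Lemma 1(d) gives

$$\delta^2\le\frac{(\beta+\frac32)^2}{6\beta}\Pi\le\frac43\Pi,\qquad w\Pi\ge\frac{5-2n}{4-n}\ge\frac12,\qquad\Gamma\ge4+\frac83w\Pi.\tag{4.4}$$

*Case II.* Put

$$c_\beta=\tfrac32+\tfrac23\beta,\qquad\delta=\theta+c_\beta\Delta,\qquad E=\theta+(1+\tfrac\beta3)\Delta,\qquad\mathcal M=wU^2r^6.$$

Then

$$X=Z+(\delta-E)p,\qquad Y=Z-\tfrac12p^2-\delta p,\qquad \mathcal M'/\mathcal M=3\theta+\beta\Delta+6p.$$

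On expanding, the cubic and quartic terms in $p$ outside $Z^2$ cancel, and

$$XY+\mathcal M^{-1}\big[\mathcal M(\tfrac16p^3+\tfrac12Ep^2)\big]'=Z^2+\big[\tfrac12E'+\tfrac12E(\beta\Delta-\theta)-\delta^2\big]p^2 .$$

So (4.3) holds with

$$\Gamma=\tfrac92+w\big[4\Pi+\tfrac12E'+\tfrac12E(\beta\Delta-\theta)-\delta^2\big].$$

Write $\Delta=-\kappa\theta$. By Lemma 1(c),

$$\kappa=1-\alpha/\beta\in[\tfrac14,\tfrac13],\qquad \gamma=\tfrac12-\beta\kappa\in[\tfrac16,\tfrac12].$$

Now use $E=(1+\frac\beta3)\varphi-\frac\beta3\theta$, the identity $\varphi'=-1/w-\varphi(\theta+\beta\Delta)$, and (2.2). They give

$$\tfrac12E'+\tfrac12E(\beta\Delta-\theta)=-\frac{3+\beta}{6w}+\frac\beta6\Pi-\theta^2\Big[(1+\tfrac\beta3)(1-\kappa)-\frac\beta4-\frac{\beta^2\kappa}6\Big].$$

Substituting this and $\delta=(1-c_\beta\kappa)\theta$ yields

$$\Gamma=4-\tfrac\beta6+(4+\tfrac\beta6)\,w(\Pi-\gamma\theta^2)+w\theta^2\kappa\big(4-\tfrac73\beta-c_\beta^2\kappa\big).$$

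The last bracket is at least $\frac53-\frac{169}{108}=\frac{11}{108}$. By Lemma 1(b), $w(\Pi-\gamma\theta^2)\ge w|\theta/y|=1/(1-\kappa)$. Consequently

$$w(\Pi-\gamma\theta^2)\ge\tfrac43,\qquad\Gamma\ge\tfrac{28}3,\qquad\Gamma\gtrsim w\Pi,\qquad\delta^2\le\tfrac{25}{64}\theta^2\le\tfrac52\gamma\theta^2.\tag{4.5}$$

### Step 4: absorbing the negative term

Let $\psi(r)$ be locally Lipschitz, with $|\psi|+|r\psi_r|\lesssim r^3+r^{q+3}$. Then

$$0=\int(U^2\psi p)'=\int U^2\big[\psi Z-\delta\psi p+(r\psi_r-(q-1)\psi)p^2\big].$$

Add this to (4.1), insert (4.3), and complete the squares in $Z$ and $p$. For any positive function $a(y)$ we get

$$\begin{aligned}\mathcal G\ge\mathcal D+2L_0&+\int U^2p^2\Big[(\Gamma-a)r^{q+3}+r\psi_r-(q-1)\psi-\tfrac32r^3\Big]\\&+\int P\Big[f-\frac{1/w+\delta^2/a}{4\Pi}\,\frac{\psi^2}{r^{q+3}}\Big].\end{aligned}\tag{4.6}$$

Choose $\psi=b(r^3-r^{q+3})$ with a constant $b$. Then

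$$r\psi_r-(q-1)\psi=b\big((4-q)r^3-4r^{q+3}\big),\qquad \frac{\psi^2}{r^{q+3}}=b^2r^{3-q}(1-r^q)^2.$$

By (4.2) and (3.7), the proposition follows if

$$(4-q)b>\tfrac32,\qquad\Gamma-a\ge4b,\qquad b^2\,\frac{1/w+\delta^2/a}{4\Pi}\le c_1 .$$

* In Case I take $b=1.01$ and $a=\frac52w\Pi$. By (4.4), $\Gamma-a\ge4+\frac1{12}>4b$. The third expression is at most $\frac{23}{30}b^2<\frac9{11}$.
* In Case II take $b=\frac85$ and $a=\frac52$. By (4.5), $\Gamma-a\ge\frac{41}6>4b$ and $1/w+\delta^2/a\le\Pi$. The third expression is therefore at most $\frac{16}{25}<\frac23$.

The first condition holds in both cases. This proves Proposition 3. ∎

In both cases $\Gamma\gtrsim w\Pi$, and (4.1) gives $J_1\le\mathcal G+3\mathcal E$. Hence we also have

$$\int wPr^{q+3}p^2\,dy\lesssim\mathcal G.\tag{4.7}$$

## 5. Evolution of strong solutions

We first recall Bernis' inequality [5], with a proof that allows zeros.

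**Lemma 4.** *If $0\le u\in C^1_c(\mathbb R)$ is smooth on $\{u>0\}$, then $\int u^{n+2}\Lambda_0^6\,dx\lesssim\int u^nu_{xxx}^2dx$.*

*Proof.* Each component of $\{|u_x|>\varepsilon\}$ has its closure in $\{u>0\}$. On such a component use $u$ as the variable, and set $\Theta=u_x^2-\varepsilon^2$. This vanishes at both ends, and $\Theta_u=2u_{xx}$. Put

$$I_i=\int u^{n-4+i}\Theta^{5/2-i}\Theta_u^i\,du\quad(i=0,1,2),\qquad B=\int u^n\Theta^{1/2}\Theta_{uu}^2du\le4\int u^nu_{xxx}^2dx.$$

Integration by parts gives $I_1=aI_0$ with $a=\frac25(3-n)$. Hence $I_2\ge aI_1$ by Cauchy–Schwarz. Also,

$$\tfrac32I_2+(n-2)I_1=-\int u^{n-2}\Theta^{3/2}\Theta_{uu}\,du\le\sqrt{I_0B}.$$

Since $\frac32a+n-2=\frac{2n-1}5>0$, it follows that $I_0+I_2\lesssim B$. One more integration by parts gives

$$\int u^{n-1}\Theta^{-1/2}|\Theta_u|^3du\le2(n-1)I_2+4\sqrt{I_2B}\lesssim B.$$

Sum over the components and let $\varepsilon\to0$, noting that $u_{xx}=0$ a.e. on $\{u>0,\ u_x=0\}$. ∎

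From now on let

$$s=\log\lambda(t),\qquad u(s,x)=\lambda h(t,\lambda x).$$

For a.e. $s$, the function $u(s)$ is admissible and $D<\infty$.

**Lemma 5.** *The function $\mathcal E(s)=\mathcal E[u(s)]$ is locally absolutely continuous, and $d\mathcal E/ds=-\mathcal G$. Moreover, for $\rho\in C^2(\mathbb R)$ we have, in integrated form,*

$$\frac d{dt}\,\frac12\int\rho h_x^2\,dx=-\int j\,(\rho h_x)_{xx}\,dx.\tag{5.1}$$

*Proof.* We first evaluate the functionals on $h$, on a compact time interval.

*The energy.* The time derivative of $\frac12\int\rho\chi_\varepsilon(h)h_x^2$ is

$$\int j\,\big[\tfrac12\rho\,\chi_\varepsilon'(h)h_x^2-(\rho\chi_\varepsilon(h)h_x)_x\big]_x\,dx .$$

The terms containing derivatives of $\chi_\varepsilon$ are bounded by $C|j|h(1+\Lambda_0^3)\mathbf 1_{\{0<h<2\varepsilon\}}$. By (S2) and Lemma 4, they tend to zero in $L^1_{t,x}$, and the other terms converge. This proves (5.1). Since $\frac d{dt}\int h^4/12=\int h^2h_xj$, we get $dF/dt=-D$.

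*The term $L$.* We have $m_t=-j$ and $m_x=h$, so $m\in H^1_{\rm loc}$. As a function of $m$, $P$ has derivative $-yU^{1-n}$. Apply the chain rule to $P\chi_\varepsilon(P)$. The bound $\int|y|U^{1-n}|j|\,dx\le\sqrt{DN}$ is integrable in time, so we may let $\varepsilon\to0$. This gives $dL/dt=K$.

*The term $H$.* Let $G_\varepsilon(z)=\int_1^z\chi_\varepsilon(v)v^{\beta-2}dv$, and let $G_0$ be the same integral without the cutoff. Then $\int\zeta hG_0(h)\,dx$ differs from $H$ by a constant, and $\int\zeta h\,dx=\int\zeta U\,dy$ is constant. The function $\zeta h|G_0(h)|$ is bounded; in Case II this follows from (3.6).

The density $\Psi(m,h)=\zeta h\,(G_\varepsilon(h)-G_\varepsilon(0))$ is supported in $\{h\ge\varepsilon\}$. It satisfies $h\Psi_h-\Psi=\chi_\varepsilon(h)\zeta h^\beta$. Hence

$$\frac d{dt}\int\Psi\,dx=\int\frac jh\,(h\Psi_h-\Psi)_x\,dx=-\int\sigma\,\Big(h^{n-2}\big(\chi_\varepsilon(h)\zeta h^\beta\big)_x\Big)_xdx .$$

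The last integrand is bounded by $C\zeta h^q\Lambda^4$, uniformly in $\varepsilon$. Integrate in time and use Lemma 2 and dominated convergence. This gives $dH/dt=-J$.

*Rescaling.* Passing from $h$ to $u$ multiplies $F$, $L$ and $r$ by $\lambda^3$, $\lambda^{-1}$ and $\lambda$, respectively. Also $dt/ds=\lambda^{n+4}$. Therefore, along $u$,

$$\frac{dF}{ds}=3F-D,\qquad\frac{dL}{ds}=K-L,\qquad\frac{dH}{ds}=\int Pr^{\beta-1}dy-J .$$

Comparison with (3.8) finishes the proof. ∎

The next lemma controls the support. Its proof follows the local energy method of [4, 18].

**Lemma 6.** *Let $h$ be a strong solution with $h\le C_0$ on $[t_1,t_2]$ and $h(t_1,x)=0$ for $x\ge R_0$. Put*

$$T(R)=\int_{t_1}^{t_2}\!\int_R^\infty h^{n+2}dx\,dt.$$

*For each $\varepsilon\in(0,1)$ there is $\varepsilon'>0$, depending only on $\varepsilon,n,g,C_0$ and $t_2-t_1$, such that $T(R_0)\le\varepsilon'$ implies $T(R_0+\varepsilon)=0$.*

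*Proof.* Let $R\ge R_0$ and $0<\tau\le1$. Take a smooth cutoff $\eta$ rising from $0$ to $1$ on $[R,R+\tau]$, with $|\eta^{(i)}|\lesssim\tau^{-i}$. Set $\rho=\eta^{2n+4}$, and $b=1/(\tau\eta)$ on $\{\eta>0\}$.

Lemma 4 applied to $\eta^2h$, together with the product rule, gives

$$\int\rho h^{n+2}\Lambda_0^6\lesssim\int\rho h^nh_{xxx}^2+\int\rho h^{n+2}(b^2\Lambda_0^4+b^6).$$

The term $b^2\Lambda_0^4$ can be absorbed on the left. Also, for any $\varepsilon_1>0$,

$$-j(\rho h_x)_{xx}\le-\tfrac12\rho h^nh_{xxx}^2+\rho h^{n+2}(\varepsilon_1\Lambda_0^6+C_{\varepsilon_1}b^6).$$

Since $\rho b^6\le\tau^{-6}$, identity (5.1) yields

$$\sup_t\int\rho h_x^2+\iint\rho\,j^2h^{-n}\lesssim\tau^{-6}T(R).$$

Now test (1.1) with $\rho$, and use $|\rho_x|\lesssim\tau^{-1}\sqrt\rho$:

$$\sup_t\int\rho h\lesssim\tau^{-4}T(R)^{1/2}\Big(\int_{t_1}^{t_2}\!\int_R^{R+1}h^n\Big)^{1/2}\lesssim\tau^{-4}T(R)^{\frac{n+1}{n+2}}.$$

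On the half-line $x\ge R+\tau$ we have $\sup h^3\lesssim\int h\int h_x^2$, and therefore

$$\int h^{n+2}\lesssim\Big(\int h\Big)^{\frac{n+4}3}\Big(\int h_x^2\Big)^{\frac{n+1}3}.$$

It follows that

$$T(R+\tau)\le C\tau^{-C}\,T(R)^{\frac{n+1}3\left(1+\frac{n+4}{n+2}\right)}.$$

The exponent of $T(R)$ exceeds $1$. Iterating with $\tau=2^{-i}\varepsilon$, $i\ge1$, proves the lemma. ∎

## 6. Proof of the theorem

Constants may now depend on $h$, and we take $s\ge0$. We work at times when $u(s)$ is admissible and $D<\infty$. The conclusions extend to all times by continuity of $F$, of $\mathcal E$, and of $s\mapsto u(s)\in L^1$.

### Step 1: convergence

Proposition 3 and Lemma 5 give

$$\mathcal E(s)\le\mathcal E(0)e^{-c_0s},\qquad\int_s^{s+1}\sqrt{\mathcal G}\le\sqrt{\mathcal E(s)}.\tag{6.1}$$

By (3.7), $|F[u]-F[U]|\lesssim\mathcal E+\sqrt{\mathcal E}\to0$. In particular, $u$ is bounded in $H^1$ and in $L^\infty$.

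Fix $\varepsilon>0$ and consider the $x$-interval $\{|y|\le\ell-\varepsilon\}$. There the $C^1$ function $x\mapsto\int_1^{r(x)}\sqrt{vV(v)}\,dv$ has total variation

$$\int\sqrt{V(r)}\,r^{3/2}|p|\,dy\le C_\varepsilon\mathcal E.$$

On the same interval, $\inf V(r)\le C_\varepsilon\mathcal E$. Therefore

$$r\to1\quad\text{uniformly on }\{|y|\le\ell-\varepsilon\}.\tag{6.2}$$

Choose $x_0(s)$ with $y(x_0)=0$, and put $z=x-x_0-y(x)$. Then $z(x_0)=0$ and $z_x=1-r$. By (6.2), $u(s,\cdot+x_0)\to U$ locally uniformly on $(-\ell,\ell)$. Since the masses are equal, the convergence also holds in $L^1(\mathbb R)$.

It remains to control $x_0$. Let $\bar x(s)=M^{-1}\int xu\,dx$. From (3.7),

$$\int P\,\frac{(1-r)^2}{1+r}\,dx\lesssim\mathcal E,\qquad\int P(1+r)\,dx\lesssim1.\tag{6.3}$$

Since $\int yu\,dx=0$ and $\mu\lesssim P$, Fubini's theorem gives

$$M|\bar x-x_0|\le\int u|z|\,dx\le\int\mu|1-r|\,dx\lesssim\sqrt{\mathcal E}.\tag{6.4}$$

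Testing (1.1) with $x$ and rescaling gives

$$M\Big(\frac{d\bar x}{ds}+\bar x\Big)=\int(Ur)^{n-1}(\sigma+P)'dy+\int yU(r^{n-1}-1)\,dy.$$

The first integral is bounded in absolute value by $\sqrt{\mathcal D}\,(\int u^ndx)^{1/2}$. The second vanishes for $n=1$. For $n>1$ it is $O(\sqrt{\mathcal E})$ by Cauchy–Schwarz, because $U/P\asymp U^{n-1}/d$ is integrable and

$$U^2(r^{n-1}-1)^2\le U^2(r^2-1)^2\lesssim U(U+u)V(r)\lesssim UV(r).$$

Thus

$$\Big|\frac{d\bar x}{ds}+\bar x\Big|\lesssim\sqrt{\mathcal G}.\tag{6.5}$$

By (6.1), (6.4) and (6.5), both $\bar x$ and $x_0$ tend to zero. So $u\to U$ in $L^1$. The $H^1$ bound gives uniform convergence and weak $H^1$ convergence. Convergence of $F$ makes the $H^1$ convergence strong. This proves part 1.

### Step 2: the contact lines

Let $R(s)=\max\{|x|:x\in\operatorname{supp}u(s)\}$. Consider the strong solution $e^sh(e^{(n+4)s}t,e^sx)$ on the fixed time interval where $1\le\lambda(t)\le2$. It starts from $u(s)$. By Step 1, it is uniformly bounded and converges to $h_*$ in $L^\infty_tL^1_x$ as $s\to\infty$.

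Apply Lemma 6 to this solution and to its reflection, with $R_0=\max(R(s),2\ell)$. For each $\varepsilon\in(0,1)$ and all large $s$, we get

$$R(s+\log2)\le\tfrac12\big(\max(R(s),2\ell)+\varepsilon\big).$$

Since $R$ is locally bounded, $\limsup R\le\ell$. Together with uniform convergence to $U$, this proves part 2.

### Step 3: an improved decay rate

Fix $c\in(2,3)$. We claim that

$$(1+o(1))\,\mathcal G\ge c\,\mathcal E\qquad\text{as }s\to\infty.\tag{6.6}$$

We first examine $\Gamma$ near $\pm\ell$.

* If $n>1$, then $w\Pi\asymp d^2U^{-n}\to\infty$, so $\Gamma\to\infty$.
* If $n=1$, then $w\Pi\ge1$ by (4.4), and $\delta^2/\Pi\lesssim\gamma\to0$ by Lemma 1. Hence $\liminf\Gamma\ge8$.

In both situations, $\liminf_{d\to0}\Gamma>4b$ for $b=\frac{3+c}{2(4-q)}$. Choose a small constant $a>0$ and $r_1<1$ close to $1$ so that

$$(4-a)r_1^q\ge3,\qquad\Gamma-a\ge4br_1^{-q}\ \text{ near }\pm\ell .$$

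Use (4.6) with $\psi=br^3(1-(r/r_1)^q)_+$. By (6.2), for large $s$ the set $\{r<r_1\}$ lies where the second inequality holds. Since $\Gamma\ge4$ everywhere, the first bracket in (4.6) is then at least $\frac c2r^3$. By (4.4) and (4.5), the second bracket is at least $f-C\mathbf 1_{\{r<r_1\}}$.

Both $f$ and $V$ vanish to second order at $1$, and

$$f_{rr}(1)-3V_{rr}(1)=(4+\beta)(q-1)+\beta(3-\beta)-4>0.$$

Thus $f\ge cV$ near $1$. The same holds for large $r$. Choose a smooth function $\omega(r)$ with values in $[0,1]$ that vanishes near $1$ and equals $1$ outside a sufficiently small neighbourhood of $1$. Then (4.6) and (3.7) give

$$\mathcal G\ge c\,\mathcal E-C\int_\Omega P\omega^2(1+r)\,dx.\tag{6.7}$$

The last integral includes the dry contribution $L_0$.

To estimate it, note that on $\{u>0\}$

$$(yP\omega^2)'=(P-A)\omega^2+2yP\omega\omega'\le P\omega^2+\beta^{-1}wP\omega'^2\lesssim PV(r)+wPr^{q+3}p^2 .$$

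On the dry part of $\Omega$, the $x$-derivative of $yP\omega^2$ is zero. Integrate from $x_0$ in either direction, and use (4.7) and Proposition 3. This gives $|y|P\omega^2\lesssim\mathcal G$. For large $s$ we have $\omega=0$ on $\{|y|\le\ell/2\}$, so

$$\sup_\Omega P\omega^2\lesssim\mathcal G.$$

By Step 2, $|\Omega|\to2\ell$. By (6.2), the set $\{x\in\Omega:|y|>\ell-\varepsilon\}$ therefore has length $2\varepsilon+o(1)$, and for large $s$ the function $\omega(r)$ vanishes outside it. The integral of $r$ over this set is $2\varepsilon$. As $\varepsilon$ is arbitrary,

$$\int_\Omega\omega^2(1+r)\,dx\to0.$$

So the last term in (6.7) is $o(1)\mathcal G$, which proves (6.6). Since $c<3$ was arbitrary,

$$\mathcal E(s)=O(e^{-2\vartheta s})\quad\text{for every }\vartheta<\tfrac32.\tag{6.8}$$

### Step 4: the $L^1$ expansion

Concavity of $\sqrt U$ gives $U(y)-U(y+z)\le2U(y)|z|/d$ for all real $z$. Since $u=rU(y)$ and $x-x_0=y+z$,

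$$\big(u-U(x-x_0)\big)_+\le U(y)|r-1|+2r\,U(y)|z|/d .$$

Integrate in $x$. For the second term use $z_x=1-r$, Fubini's theorem, and the bound $\int_{|y|}^\ell U/d\lesssim U(y)$, which follows from (1.3). Since the masses are equal,

$$\|u-U(\cdot-x_0)\|_{L^1}\lesssim\int_\Omega U(y)|1-r|\,dx\lesssim\sqrt{\mathcal E}\,\Big(\int_\Omega\frac{U^2}P(1+r)\,dx\Big)^{1/2}\lesssim\sqrt{\mathcal E}.$$

Here we used (6.3), the boundedness of $U^2/P\asymp U^n/d$, and the bound on $|\Omega|$.

Take $1<\vartheta<\frac32$. By (6.1), (6.5) and (6.8), the centre of mass $e^s\bar x(s)$ of $h(t)$ converges to a finite limit $x_\infty$, and

$$\bar x(s)=x_\infty e^{-s}+O(e^{-\vartheta s}).$$

By (6.4), the same expansion holds for $x_0$. Since $U'\in L^1$, we conclude that

$$\|u(s)-U(\cdot-x_\infty e^{-s})\|_{L^1}=O(e^{-\vartheta s}).$$

The rescaling preserves the $L^1$ norm, so this is part 3. ∎

## References

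1. F. Ben Belgacem, M. V. Gnann, C. Kuehn, *A dynamical systems approach for the contact-line singularity in thin-film flows*, arXiv:1602.02733.
2. E. Beretta, Nonlinear Anal. 29 (1997).
3. E. Beretta, M. Bertsch, R. Dal Passo, Arch. Rational Mech. Anal. 129 (1995).
4. F. Bernis, Adv. Differential Equations 1 (1996); C. R. Acad. Sci. Paris Sér. I 322 (1996).
5. F. Bernis, *Integral inequalities with applications to nonlinear degenerate parabolic equations*, in Nonlinear Problems in Applied Mathematics, SIAM, 1996.
6. F. Bernis, A. Friedman, J. Differential Equations 83 (1990).
7. F. Bernis, L. A. Peletier, S. M. Williams, Nonlinear Anal. 18 (1992).
8. A. J. Bernoff, T. P. Witelski, Appl. Math. Lett. 15 (2002).
9. A. L. Bertozzi, M. Pugh, Comm. Pure Appl. Math. 49 (1996); Nonlinearity 7 (1994).
10. M. Bukal, *Improved equilibration rates to self-similarity for strong solutions of a thin-film and related evolution equations*, arXiv:2511.06553.
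11. E. A. Carlen, S. Ulusoy, J. Differential Equations 241 (2007).
12. J. A. Carrillo, G. Toscani, Comm. Math. Phys. 225 (2002).
13. R. Dal Passo, L. Giacomelli, A. Shishkov, Comm. Partial Differential Equations 26 (2001).
14. L. Giacomelli, M. V. Gnann, H. Knüpfer, F. Otto, J. Differential Equations 257 (2014).
15. M. V. Gnann, SIAM J. Math. Anal. 47 (2015).
16. M. V. Gnann, S. Ibrahim, *Well-posedness and stability of the self-similar profile for a thin-film equation with gravity*, arXiv:2602.16549.
17. M. V. Gnann, A. C. Wisse, *Classical solutions to the thin-film equation with general mobility in the perfect-wetting regime*, arXiv:2310.20400.
18. J. Hulshof, A. Shishkov, Adv. Differential Equations 3 (1998).
19. A. Jüngel, D. Matthes, Nonlinearity 19 (2006).
20. M. Majdoub, S. Tayachi, Interfaces Free Bound. 24 (2022).
21. D. Matthes, R. J. McCann, G. Savaré, Comm. Partial Differential Equations 34 (2009).
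22. C. Parsch, preprint (2025), as described in [16, §2.3].
23. C. Seis, D. Winkler, *Invariant manifolds for the thin film equation*, arXiv:2212.02262.
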